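\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb Z}
\newcommand{\om}{\omega}
\newcommand{\vr}{\varrho}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ev}{\mathbf E}
\newcommand{\Pv}{\mathbf P}
\newcommand{\Eh}{\widehat{\mathbf E}}
\newcommand{\Ph}{\widehat{\mathbf P}}
\newcommand{\Vv}{\mathbf{Var}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\hs}{\mathsf h}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Rc}{\mathcal R}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\smallskip\noindent\ignorespaces}

\begin{document}

\title{Law of the iterated logarithm and sharp tails for the second class particle in attractive zero range processes}
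\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a law of the iterated logarithm for the second class particle in every stationary nearest neighbor zero range process on $\Zb$ with nondecreasing Lipschitz rates. Its deviation from the characteristic has the exact envelope
$\frac32(2\chi f''(\vr)^2\,t^2\log\log t)^{1/3}$, where $f$ is the flux, $\vr$ the density and $\chi$ the variance of an occupation number. When $f''(\vr)\ne0$ we also find the exact constant in the cubic tail exponent, for deviations up to $o(t^{2/3}(\log t)^{1/3})$, and show that every moment has the order predicted by $t^{2/3}$ scaling. The rates need not be concave and the process need not be exactly solvable. The upper bounds come from a comparison in convex order with the KPZ equation. The lower bounds come from a traveling wave that carries second class particles.
\end{abstract}

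\noindent{\bf Keywords:} zero range process, second class particle, law of the iterated logarithm, moderate deviations, KPZ universality

\medskip
\noindent{\bf Mathematics Subject Classification:} 60K35, 60F15, 82C22

\section{Introduction}

In a zero range process on $\Zb$, a site that holds $k$ particles sends one of them to a neighbor at rate $g(k)$. An extra particle added to the stationary process creates a discrepancy, called the second class particle. On average its position $Q(t)$ follows the characteristic $Vt$ of the hydrodynamic equation. We determine exactly how far it strays from this line, for all nondecreasing Lipschitz rates $g$.

Bal\'azs and Komj\'athy \cite{BK}, building on work for simple exclusion \cite{BS10}, treated the totally asymmetric process with $g(k)=\ind\{k>0\}$. They proved that the $m$-th moment of $|Q(t)-Vt|$ has order $t^{2m/3}$ for $1\le m<3$. With Sepp\"al\"ainen \cite{BKS} they isolated the coupling property behind the proof, microscopic concavity. They verified it for totally asymmetric processes with concave rates whose increments decay geometrically. Recent variance bounds for a large class of lattice growth models \cite{KSZ} likewise assume a convexity property of the local dynamics.

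More is known for exactly solvable models. Limit laws were found for the stationary totally asymmetric exclusion process \cite{FS} and for $q$-TASEP \cite{IS}. Tail bounds of the form $e^{-cr^3}$ hold for exit points in exponential last passage percolation \cite{EJS} and for the second class particle of simple exclusion \cite{LS}. Agarwal and Basu \cite{AB} found the sharp constants for midpoints and endpoints of geodesics in exponential last passage percolation. Laws of the iterated logarithm for passage times were studied in \cite{Led,BGHK}.

We show that the tail of $Q(t)$ has a universal cubic rate, in which the model enters only through the compressibility and the curvature of the flux. This gives the law of the iterated logarithm with its constant. It also extends the theorem of \cite{BK} to all moments and to all our processes with curved flux. In the normalization of Pr\"ahofer and Spohn our tail constant is $8/27=0.296\ldots$. This agrees with their numerical value of about $0.295$ for the stationary KPZ scaling function \cite{PS}.

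The proofs use attractivity and the product form of the stationary measure. For the upper bound we interpolate between the particle system and an independent stochastic heat equation. Attractivity makes the derivative along this interpolation nonnegative, up to a small error. The computation borrows the Cole--Hopf transform of a mollified height from Funaki and Quastel \cite{FQ} and Gubinelli and Perkowski \cite{GP}, where the constant $1/24$ arises in the same way. Our Lemma \ref{lm:gauss} takes the place of the second order Boltzmann--Gibbs principle of \cite{GJ}. The only input from exact solvability is the lower tail estimate of Corwin and Ghosal \cite{CG} for the KPZ equation. For the lower bound we use the idea of Jensen and Varadhan \cite{Var} that time reversal gives the cost of a non-entropic shock.

\section{The zero range process and the results}

\head{The process, its heights and the second class particles}
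Fix $p,q\ge0$ with $p+q=1$, and a function $g$ on $\{0,1,\dots\}$ with
\[
g(0)=0<g(1),\qquad 0\le g(k+1)-g(k)\le g_*<\infty .
\]
Each site $x$ has two independent Poisson processes on $(0,\infty)^2$, of intensities $p$ and $q$, which we call clocks. A point $(t,u)$ of the first moves a particle from $x$ to $x+1$ at time $t$ if $u\le g(\om_x(t-))$. The second governs jumps to $x-1$ in the same way. See \cite{And} for the existence of this process $\om(t)$.

The heights satisfy $h_{x-1}-h_x=\om_x$. The height $h_x$ goes up by one at each jump from $x$ to $x+1$, and down by one at each jump back. Heights are determined up to a common additive constant. Under common clocks the sitewise order of height functions is preserved.

For each density $\vr>0$ there is a unique $\phi$ for which $\mu(k)\propto\phi^k/(g(1)\cdots g(k))$ has mean $\vr$. This law has an exponential tail. Its product over $\Zb$, also written $\mu$, is stationary, and $\Pv,\Ev$ refer to the stationary process. The time reversal of this process is the process with $p$ and $q$ exchanged. The compressibility, the flux and the characteristic speed are
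\[
\chi=\Vv(\om_0),\qquad f(\vr)=(p-q)\phi,\qquad V=f'(\vr)=(p-q)\phi/\chi .
\]

Run the processes started from $\om$ and $\om+\delta_x$ with common clocks. At time $t$ they differ at a single site $Q_x(t)$, and we put $Q=Q_0$. The $Q_x$ make nearest neighbor jumps at rates at most $g_*$, and they coalesce when they meet. Hence $Q_x(t)\le Q_{x+1}(t)$. Set
\[
w(k)=\frac1{\mu(k)}\sum_{j>k}(j-\vr)\mu(j),\qquad d\Ph=\chi^{-1}w(\om_0(0))\,d\Pv .
\]
Then $\Ph$ is the law used in \cite{BK,BKS}, and by \cite{BS07}
\begin{equation}\label{eq:var}
\Vv\bigl(h_z(t)-h_0(0)\bigr)=\chi\,\Eh|Q(t)-z| .
\end{equation}

Throughout, $c,C$ are positive constants that may change from line to line and do not depend on time. The ratio $\mu(k+1)/\mu(k)$ is at least $\phi/(g_*(k+1))$, and it stays below a constant smaller than one for large $k$. Therefore $c\le w(k)\le C(1+k)$. By H\"older's inequality, the two theorems below hold under $\Pv$ if and only if they hold under $\Ph$.

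\head{Fluctuations of the second class particle}
The results are expressed through the constant
\[
\sigma=\tfrac32\bigl(2\chi f''(\vr)^2\bigr)^{1/3}.
\]

\begin{tm}\label{tm:lil}
For every $g,p,q$ as above and every $\vr>0$, almost surely
\[
\limsup_{t\to\infty}\frac{Q(t)-Vt}{t^{2/3}(\log\log t)^{1/3}}=\sigma,
\qquad
\liminf_{t\to\infty}\frac{Q(t)-Vt}{t^{2/3}(\log\log t)^{1/3}}=-\sigma .
\]
\end{tm}

For the process of \cite{BK} we have $\sigma=3\vr^{1/3}(1+\vr)^{-5/3}$. More generally, $\sigma>0$ at all densities if $p\ne q$ and $g$ is concave and not linear \cite{BKS}.

\begin{tm}\label{tm:tail}
{\rm(a)} For all $t\ge1$ and $r\ge0$,
\[
\Ph\Bigl\{\sup_{s\le t}|Q(s)-Vs|>rt^{2/3}\Bigr\}\le Ce^{-cr}.
\]
{\rm(b)} Suppose $f''(\vr)\ne0$. If $t,r\to\infty$ with $r^3=o(\log t)$, then for either sign
\[
\Ph\bigl\{\pm(Q(t)-Vt)>r\sigma t^{2/3}\bigr\}=\exp\{-(1+o(1))r^3\}.
\]
\end{tm}

We expect (b) to hold whenever $1\ll r\ll t^{1/3}$, but we do not prove this. The stated range is enough for Theorem \ref{tm:lil} and for all moments.

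\begin{cor}
Suppose $f''(\vr)\ne0$. For every $m>0$ there are $t_0,C_m<\infty$ such that
\[
C_m^{-1}\le\Eh\Bigl|\frac{Q(t)-Vt}{t^{2/3}}\Bigr|^m\le C_m\qquad(t\ge t_0).
\]
The lower and upper limits, as $t\to\infty$, of the $m$-th root of this moment are both asymptotic to $\sigma(m/3e)^{1/3}$ as $m\to\infty$.
\end{cor}

\begin{proof}
Fix $r$ and take the lower and upper limits in $t$ of the probability in (b). By a diagonal argument both are $e^{-(1+o(1))r^3}$ as $r\to\infty$. Now integrate against $mr^{m-1}dr$. Part (a) allows Fatou's lemma to be used in both directions. Finally, $\Gamma(1+m/3)^{1/m}\sim(m/3e)^{1/3}$.
\end{proof}

In particular, when $f''(\vr)\neq0$ the current across the characteristic has variance of order $t^{2/3}$ by \eqref{eq:var}, and the diffusivity $t^{-1}\Eh(Q(t)-Vt)^2$ has order $t^{1/3}$.

Section \ref{sc:ub} proves Theorem \ref{tm:tail}(a) and the upper bounds in the other two statements. Section \ref{sc:lb} proves the lower bounds.

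\section{Upper bound}\label{sc:ub}

\head{Integration by parts}
Write $D_xG=G(\om+\delta_x)-G(\om)$, $\bar\om_x=\om_x-\vr$, $w_x=w(\om_x)$ and $\bar w_x=w_x-\chi$. The function $G$ may also depend on randomness independent of $\om$, such as the clocks. For a $\mu$-centered function $b$ of at most linear growth, summation by parts gives
\begin{equation}\label{eq:ibp}
\Ev[b(\om_x)G]=\Ev[b^\sharp(\om_x)D_xG],\qquad
b^\sharp(k)=\frac1{\mu(k)}\sum_{j>k}b(j)\mu(j).
\end{equation}
The function $b^\sharp$ has at most linear growth, and its mean is $\Ev[b(\om_0)\bar\om_0]$. We have $\bar\om^\sharp=w$ and $(g-\phi)^\sharp=\phi$. Also $\Ev\bar\om_0^3=2\Ev[w_0\bar\om_0]+\chi$ by \eqref{eq:ibp}, while $d\phi/d\vr=\phi/\chi$ and $d\chi/d\vr=\Ev\bar\om_0^3/\chi$. Therefore
\begin{equation}\label{eq:curv}
f''(\vr)=-2V\chi^{-2}\,\Ev[\bar w_0\bar\om_0].
\end{equation}

We also use a variance inequality of Cacoullos type \cite{Cac}. For $I\subset\Zb$,
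\begin{equation}\label{eq:poinc}
\Ev\,\Vv\bigl(G\mid(\om_x)_{x\in I},\text{ clocks}\bigr)\le\sum_{x\notin I}\Ev[w_x(D_xG)^2].
\end{equation}
For one variable, take an independent copy $\om_x'$, apply the Cauchy--Schwarz inequality to $G(\om_x')-G(\om_x)$, and use $\Ev[(\om_x'-\om_x)\ind\{\om_x\le k<\om_x'\}]=w(k)\mu(k)$. The general case follows by tensorization.

Given $z$ and $t$, let $Y=\max\{x:Q_x(t)\le z\}$. Since the $Q_x$ are ordered, $Q_x(t)>z$ exactly when $x>Y$. Counting particles gives
\begin{equation}\label{eq:Dh}
D_x\bigl(h_z(t)-h_y(0)\bigr)=\ind\{x>Y\}-\ind\{x>y\}.
\end{equation}
Thus a sum of independent centered variables weighted by $\ind\{Q_x(t)>z\}$ is a partial sum, and a maximal inequality controls it. We use this repeatedly.

\head{An exponential bound}
We begin with a single time.

\begin{lm}\label{lm:exp}
For $t\ge1$ we have $\Eh\exp\{c|Q(t)-Vt|/t^{2/3}\}\le C$.
\end{lm}

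\begin{proof}
By \eqref{eq:ibp}, $\chi\Ph\{Q(s)=z\}=\Ev[\bar\om_0(0)\om_z(s)]$. The adjoint generator maps $\om_0$ to $pg(\om_1)+qg(\om_{-1})-g(\om_0)$. Using \eqref{eq:ibp} again,
\[
\frac d{ds}\Ph\{Q(s)=z\}=\frac\phi\chi\Bigl(p\Pv\{Q(s)=z-1\}+q\Pv\{Q(s)=z+1\}-\Pv\{Q(s)=z\}\Bigr).
\]
Put $\ell=t^{2/3}$, $\lambda=e^{-Ks/t}$, $\theta=(1+(x-Vs)^2/\ell^2)^{1/2}$ and $\Phi(s,x)=e^{\lambda\theta}$. The constants below do not depend on $K$. With all functions evaluated at $(s,Q(s))$,
\begin{equation}\label{eq:gron}
\frac d{ds}\Eh\Phi\le-\frac{K\lambda}t\Eh[\theta\Phi]+\frac{C\lambda}{\ell^2}\Ev\Phi-\frac V\chi\Ev[\bar w_0\,\partial_x\Phi].
\end{equation}
Let $d_z=\partial_x\Phi(s,z+1)-\partial_x\Phi(s,z)$. By translation invariance,
\[
\Ev[\bar w_0\,\partial_x\Phi]=\sum_zd_z\,\Ev\bigl[\bar w_{-z}\ind\{Q_{-z}(s)>0\}\bigr].
\]
Consider the block $j\ell\le z-Vs<(j+1)\ell$, where $j\ge0$. There $|d_z|\le C\alpha_j\ell^{-2}$, with $\alpha_j=(\lambda^2+\lambda(1+j)^{-3})e^{\lambda j}$. The random sum over this block is a partial sum of the independent centered variables $d_z\bar w_{-z}$. By the inequalities of Bernstein and Doob, its $L^m$ norm is at most $Cm\alpha_j\ell^{-3/2}=Cm\alpha_j/t$ for $m\ge2$. It vanishes outside an event of probability at most $P_j=\Pv\{|Q(s)-Vs|\ge j\ell\}$. H\"older's inequality with $m=2+\log(1/P_j)$ bounds its absolute mean by
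\[
Ct^{-1}\alpha_jP_j\bigl(2+\log(1/P_j)\bigr)\le Ct^{-1}\alpha_j\bigl((1+j)P_j+e^{-2j}\bigr).
\]
The blocks to the left of $Vs$ obey the same bound, after we replace the indicator by $-\ind\{Q_{-z}(s)\le0\}$. Summation over $j$ gives
\[
|\Ev[\bar w_0\,\partial_x\Phi]|\le Ct^{-1}\bigl(\lambda\Ev[\theta\Phi]+1\bigr).
\]
Since $\Pv\le C\Ph$, for large $K$ the right side of \eqref{eq:gron} is at most $C/t$. Integrate over $[0,t]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:tail}(a)]
We work under $\Pv$ and take $r\ge1$. For $0\le i\le n=\lfloor\log_2t\rfloor$ put $d_i=\lceil rt^{2/3}2^{-i/2}\rceil$. At each time $s=jt2^{-i}<t$, start a second class particle from every site of $d_i\Zb$ within $16rt^{2/3}$ of $Vs$, and run it for time $t2^{-i}$. By Lemma \ref{lm:exp}, each of them ends within $d_i$ of its own characteristic, except on an event of probability at most $C\sum_i2^{3i/2}e^{-cr2^{i/6}}\le Ce^{-cr}$.

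Any multiple of $t2^{-n}$ in $[0,t]$ is reached from $0$ by at most one dyadic step of each level. During a step of level $i$, the particle $Q$ is trapped between two neighboring particles of that level, so its deviation grows by at most $2d_i$. At these times the deviation is therefore at most $2\sum d_i\le14rt^{2/3}$. The remaining intervals have length at most $2$. The probability that $Q$ makes more than $rt^{2/3}$ jumps in one of them is at most $Cte^{-rt^{2/3}}\le Ce^{-cr}$.
\end{proof}

\head{Comparison with the stochastic heat equation}
After a reflection of $\Zb$ we may assume $f''(\vr)\ge0$. If $f''(\vr)>0$, put $\beta=f''(\vr)$ and $\vartheta=1$. Otherwise put $\beta=1$ and $\vartheta=0$. We use parameters
\[
N\to\infty,\quad 1\le T=o(\log N),\quad \Theta=\frac{N^{3/2}}{\beta\sqrt\chi},\quad t=\Theta T,\quad \ve=\frac{\lceil N^{0.99}\rceil}N .
\]
Thus $e^{CT}=N^{o(1)}$. We write $A\simeq B$ if $A-B=O(N^{-c})$, uniformly in $s\in[0,T]$.

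Let $\kappa$ be the convolution of $\ind_{[-1/2,1/2]}$ with a smooth even probability density supported in $[-\frac14,\frac14]$, and let $\kappa_y(v)=\ve^{-1}\kappa((v-y)/\ve)$. At time $\Theta s$ we give site $x$ the coordinate $v_x=(x-V\Theta s)/N$, and we identify a function of $v$ with the sequence of its values at the $v_x$. Since $\ve N$ is an integer, $N^{-1}\sum_x\kappa_y(v_x)=1$ for every $y$. Define
\[
\tilde h_x(u)=\frac{h_x(u)+\vr x-f(\vr)u}{\sqrt{\chi N}},\qquad
\hs_s(y)=\frac1N\sum_x\kappa_y(v_x)\,\tilde h_x(\Theta s).
\]
Let $b=-2V(w-\chi)/(\beta\chi)$, so that $\Ev[b(\om_0)\bar\om_0]=\vartheta\chi$ by \eqref{eq:curv}. For a finitely supported sequence $a$ put $|a|^2=N^{-1}\sum a_x^2$ and
\[
\xi(a)=\frac{\sum a_x\bar\om_x}{\sqrt{\chi N}},\qquad
\zeta(a)=\frac{\sum a_xb(\om_x)}{\sqrt{\chi N}},\qquad
\partial_aG=\sqrt{\frac\chi N}\sum_xa_xD_xG .
\]
The next lemma says that $\xi$ behaves like a white noise, and $\zeta$ like $\vartheta\xi$, when tested against a function $G$ for which we control
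\[
\mathcal N(G)=|G|+\sqrt N\Bigl(\sup_x|D_xG|+\sum_x|D_{x+1}G-D_xG|\Bigr).
\]

\begin{lm}\label{lm:gauss}
Let $a$ be deterministic, supported on at most $N$ sites, with total variation $O(\ve^{-2})$. Up to errors $O(N^{-1/3}\|\mathcal N(G)\|_{3/2})$,
\begin{gather}
\Ev[\xi(a)G]=\Ev\,\partial_aG,\qquad \Ev[\zeta(a)G]=\vartheta\,\Ev\,\partial_aG,\label{eq:g1}\\
\vartheta\,\Ev[(\xi(a)^2-|a|^2)G]=\Ev[\zeta(a)\,\partial_aG].\label{eq:g2}
\end{gather}
\end{lm}

\begin{proof}
By \eqref{eq:ibp}, the error in the first identity is $(\chi N)^{-1/2}\Ev\sum a_x\bar w_xD_xG$. Sum by parts. The largest partial sum of $a_x\bar w_x$ is $O(\sqrt N\ve^{-2})$ in every $L^m$, so the error is $O(N^{-1/2}\ve^{-2}\|\mathcal N(G)\|_{6/5})$. The second identity is proved in the same way, with $b^\sharp$ in place of $w$.

Abbreviate $\xi=\xi(a)$ and $\zeta=\zeta(a)$. We have $\mathcal N(\xi G)\le C(|\xi|+\ve^{-2})\mathcal N(G)$. The two identities, applied to $\xi G$, show that $\Ev[\zeta\xi G]$ equals $\vartheta\Ev[\xi^2G]$ within the allowed error. On the other hand, \eqref{eq:ibp} gives exactly
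\[
\Ev[\xi\zeta G]=\frac1{\sqrt{\chi N}}\sum_xa_x\Ev[w_x\zeta D_xG]
+\frac1{\chi N}\sum_xa_x^2\,\Ev\bigl[w_x\,D_xb(\om_x)\,(G+D_xG)\bigr].
\]
In the first sum we replace $w_x$ by $\chi$ as before. In the second we drop $D_xG$, and replace the independent variables $w_xD_xb(\om_x)$ by their mean $\vartheta\chi$. Each step costs $O(N^{-1/2}\ve^{-4}\|\mathcal N(G)\|_{3/2})$. What remains is $\Ev[\zeta\partial_aG]+\vartheta|a|^2\Ev G$.
\end{proof}

Let $Z$ solve $\partial_sZ=\frac12\partial_y^2Z+Z\dot{\mathcal W}$ with $Z_0=\kappa$, where the space-time white noise $\dot{\mathcal W}$ is independent of the particles. Let $\Rc_s$ be the fundamental solution divided by the heat kernel $\mathsf p_s$. Its law does not depend on the two spatial variables. It satisfies $\Ev\Rc_s=1$ and $\|\Rc_s\|_m\le C_me^{C_ms}$; see \cite{AJRS,CD}. Theorem 1.1 of \cite{CG} implies
\[
\Pv\{\log\Rc_s+s/24\le-us^{1/3}\}\le Ce^{-cu^{5/2}}\qquad(s\ge1,\ u\ge0).
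\]
Hence $\|1/\Rc_s\|_m\le C_m\exp(s/24+C_ms^{5/9})$. This extends to $s\le1$ by Jensen's inequality. Indeed, by scaling $\Rc_s$ then has the law of $\Rc_1$ at noise strength $s^{1/4}$, which is a conditional expectation of $\Rc_1$. The ratio $\tilde Z_s(y)=Z_s(y)/(\mathsf p_s*\kappa)(y)$ is an average of copies of $\Rc_s$, so
\begin{equation}\label{eq:she}
\Ev\tilde Z_s(y)=1,\quad\|\tilde Z_s(y)\|_m\le C_me^{C_ms},\quad\|1/\tilde Z_s(y)\|_m\le C_me^{s/24+C_ms^{5/9}}.
\end{equation}
The mild equation and Burkholder's inequality also give $\|Z_s(y)-Z_s(y')\|_m\le C_me^{C_ms}|y-y'|^{1/2}$. Define a free energy and a probability density by
\[
\Lambda_s=\log\int e^{-\hs_s(y)}Z_s(y)\,dy,\qquad \pi_s(y)=e^{-\hs_s(y)-\Lambda_s}Z_s(y).
\]
For fixed $m$, $s\le T$ and $|y-y'|\le\ve$ we have
\begin{equation}\label{eq:pi}
\|\Lambda_s+\hs_s(0)\|_m+e^{|y|}\|\pi_s(y)\|_m+\ve^{-1/4}e^{|y|}\|\pi_s(y)-\pi_s(y')\|_m\le N^{o(1)}.
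\end{equation}
To see this, note that $\|e^{\pm(\hs_s(y)-\hs_s(0))}\|_m\le e^{C_m(1+|y|)}$ and $\|\hs_s(y)-\hs_s(y')\|_m\le C_m\ve^{1/2}$. For every $K$ we have $\mathsf p_s*\kappa(y)\le C_Ke^{C_Ks-K|y|}$. The moments of $e^{-\Lambda_s-\hs_s(0)}$ are bounded by restricting the integral to $[-\frac14,\frac14]$ and using Jensen's inequality and \eqref{eq:she}. H\"older's inequality now gives \eqref{eq:pi}. For its last term, take the geometric mean of the regularity bound and the decay bound on $Z_s(y)-Z_s(y')$.

Fix a site $z$ with $|z-Vt|\le2N\log^2N$. The interpolating variable is
\[
W_s=\tilde h_z(t)+\Lambda_s+s/24,\qquad 0\le s\le T.
\]
At $s=0$ it is essentially the centered particle current. At $s=T$ it involves only $Z$ and the configuration at one time. Let $Y_s$ be the variable $Y$ of \eqref{eq:Dh} for second class particles started at time $\Theta s$. Put $\bar\pi_s(v)=\int\pi_s(y)\kappa_y(v)\,dy$.

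\begin{pr}\label{pr:comp}
Let $\vartheta=1$, and suppose that $|\psi'(0)|$, $|\psi''|$ and $|\psi'''|$ are bounded by a constant. Then
\[
\frac d{ds}\Ev\psi(W_s)\simeq\frac12\Ev\bigl[\psi''(W_s)\,\bar\pi_s(v_{Y_s})\bigr].
\]
In particular $\Ev\psi(W_0)\le\Ev\psi(W_T)+O(N^{-c})$ if $\psi$ is convex.
\end{pr}

\begin{proof}
Fix $s$ and drop it from the notation. From now on $\om=\om(\Theta s)$, and $\psi',\psi''$ are evaluated at $W$. By \eqref{eq:var}, Theorem \ref{tm:tail}(a) and \eqref{eq:pi}, $\|W\|_2\le N^{o(1)}$. Put $G_y=\pi(y)\psi'$. It is a function of $\om$, the later clocks and $Z$.

{\sl Step 1: the derivative.} Summation by parts shows that $\hs'(y)=-\xi(\kappa_y)$ and $\hs''(y)=\xi(\kappa_y')$, up to $O(N^{-1}\ve^{-3})$ in every $L^m$. Three objects in $\Lambda_s$ vary with $s$.

For $Z_s$ we condition on the particles and use It\^o's formula, with $(e^{-\hs})''=(\hs'^2-\hs'')e^{-\hs}$.

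For the heights we condition on $Z$ and on the evolution after time $\Theta s$, and use the generator of the reversed process. Backwards in time, $h_x$ falls at rate $pg(\om_{x+1})$ and rises at rate $qg(\om_x)$. A jump changes $\hs(y)$ by $O(N^{-3/2}\kappa_y(v_x))$. The second order Taylor terms therefore contribute at most $N^{o(1)}\Theta N^{-2}\ve^{-1}\simeq0$.

The motion of the coordinates $v_x$ adds $V\Theta N^{-1}\hs'(y)$ to the drift of $\hs(y)$. Up to $O(N^{-1/2}\ve^{-3})$ in every $L^m$, the total drift of $\hs(y)$ is
\[
J(y)=\frac1{\beta\chi}\sum_x\kappa_y(v_x)\bigl[(p-q)(g(\om_x)-\phi)-V\bar\om_x\bigr].
\]
All terms are integrable by \eqref{eq:pi}, and we obtain
\begin{multline}\label{eq:der}
\frac d{ds}\Ev\psi(W)\simeq\int\Ev\Bigl[\Bigl(\tfrac12\xi(\kappa_y)^2-\tfrac12\xi(\kappa_y')-J(y)\Bigr)G_y\Bigr]dy\\
+\frac12\Ev\Bigl[(\psi''-\psi')\int\pi^2\Bigr]+\frac1{24}\Ev\psi' .
\end{multline}

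{\sl Step 2: the gradient of $G_y$.} Passing from $\om+\delta_x$ to $\om+\delta_{x+1}$ raises the single height $h_x$ by one. This raises $\sqrt{\chi N}\,\hs(y)$ by $\kappa_y(v_x)/N$. By \eqref{eq:Dh} it raises $h_z(t)$ by $\ind\{Y=x\}$. The heights of both configurations are within one of those of $\om$. Hence their densities $\pi$ agree with that of $\om$ up to a factor $1+O(N^{-1/2})$, and their values of $W$ up to $O(N^{-1/2})$. By the mean value theorem,
\begin{multline}\label{eq:grad}
\sqrt{\chi N}\,(D_{x+1}-D_x)G_y\\
=\pi(y)\Bigl[\psi'\,\frac{\bar\pi(v_x)-\kappa_y(v_x)}N+\psi''\Bigl(\ind\{Y=x\}-\frac{\bar\pi(v_x)}N\Bigr)\Bigr],
\end{multline}
with errors whose absolute sum over $x$ is $O(N^{-1/2}\pi(y)(1+|W|))$. In particular $\mathcal N(G_y)\le C\pi(y)(1+|W|)$. The errors from Lemma \ref{lm:gauss} are therefore $\simeq0$ after integration in $y$.

Suppose $a$ is a possibly random sequence with sum zero, and let $A_x=N^{-1}\sum_{x'>x}a_{x'}$ be its tail sums. Then
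\[
\partial_aG=\sqrt{\chi N}\sum_xA_x(D_{x+1}-D_x)G .
\]
For $a=-\kappa_y'$ we have $A_x\simeq\kappa_y(v_x)$. Also $N^{-1}\sum\bar\pi(v_x)^2\simeq\int\pi^2$ in $L^2$ by \eqref{eq:pi}. So \eqref{eq:g1} and \eqref{eq:grad} give
\begin{equation}\label{eq:visc}
-\int\Ev[\xi(\kappa_y')G_y]\,dy\simeq\Ev\Bigl[(\psi'-\psi'')\int\pi^2+\psi''\bar\pi(v_Y)\Bigr]-\int|\kappa_y|^2\,\Ev G_y\,dy .
\end{equation}

Next let $a^y$ be a family of sequences with sum zero. Assume that $A^y_x$ vanishes for $|v_x-y|>\ve$, and that $M_y=\sup_x|A^y_x|$ is $O(\ve^{-1/2})$ in every $L^m$. Then
\begin{equation}\label{eq:small}
\sup_x\int\pi(y)|A^y_x|\,dy\le(2\ve)^{3/4}\Bigl(\int\pi(y)^4M_y^4\,dy\Bigr)^{1/4},
\end{equation}
and the right side has $L^4$ norm at most $N^{o(1)}\ve^{1/4}$. The weights $\bar\pi(v_x)/N$ and $\ind\{Y=x\}$ in \eqref{eq:grad} sum to one over $x$ and do not depend on $y$. By \eqref{eq:small}, only the term with $\kappa_y$ survives:
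\begin{equation}\label{eq:diag}
\int\Ev\,\partial_{a^y}G_y\,dy\simeq-\int\Ev\Bigl[\frac1N\sum_x\kappa_y(v_x)A^y_x\;G_y\Bigr]dy .
\end{equation}

{\sl Step 3: the nonlinear terms.} By \eqref{eq:ibp} and the definition of $b$, we have $2\Ev[J(y)G]=\Ev\sum_x\kappa_y(v_x)b(\om_x)D_xG$. With \eqref{eq:g2} this gives, within the error of Lemma \ref{lm:gauss},
\begin{equation}\label{eq:BG}
\Ev\bigl[\bigl(\vartheta(\xi(\kappa_y)^2-|\kappa_y|^2)-2J(y)\bigr)G\bigr]=\Ev\,\partial_{a^y}G,
\end{equation}
where $a^y_x=\kappa_y(v_x)\bigl(\zeta(\kappa_y)-\sqrt{N/\chi}\,b(\om_x)\bigr)$. This sequence has sum zero, and by Doob's inequality it satisfies the assumptions of \eqref{eq:diag}.

Put $K_x=N^{-1}\sum_{x'<x}\kappa_y(v_{x'})$ and $k=N^{-1}\sum_x\kappa_y(v_x)K_x\simeq\frac12$. Changing the order of summation,
\[
\frac1N\sum_x\kappa_y(v_x)A^y_x=\zeta(e^y),\qquad e^y_x=\kappa_y(v_x)(k-K_x).
\]
The deterministic sequence $e^y$ also has sum zero. Its tail sums are $\simeq-\frac12K_x(1-K_x)$. Their average against $\kappa_y$ is $\simeq-\frac12\int_0^1u(1-u)\,du=-\frac1{12}$. We apply \eqref{eq:diag}, then \eqref{eq:g1}, then \eqref{eq:diag} again:
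\begin{multline*}
\int\Ev\bigl[(\xi(\kappa_y)^2-|\kappa_y|^2-2J(y))G_y\bigr]dy\\
\simeq-\int\Ev[\zeta(e^y)G_y]\,dy\simeq-\int\Ev\,\partial_{e^y}G_y\,dy\simeq-\frac1{12}\Ev\psi'.
\end{multline*}
Insert this and \eqref{eq:visc} into \eqref{eq:der}. Everything cancels except $\frac12\Ev[\psi''\bar\pi(v_Y)]$.
\end{proof}

\head{Proof of the upper bound}
By Markov's inequality, the next lemma contains the upper bound in Theorem \ref{tm:tail}(b).

\begin{lm}\label{lm:up}
If $f''(\vr)\ne0$ and $t,r$ are as in Theorem \ref{tm:tail}(b), then
\[
\Eh\bigl(|Q(t)-Vt|-r\sigma t^{2/3}\bigr)_+\le t^{2/3}e^{-(1+o(1))r^3}.
\]
If $f''(\vr)=0$, then $\Ph\{|Q(t)-Vt|>Ct^{2/3}\}\le Ct^{-c}$.
\end{lm}

\begin{proof}
We treat deviations to the right. For the other side, place $z$ and $z'$ below to the left of $Vt$.

First let $\vartheta=1$. Take $T=2r^3$ and determine $N$ from $t=\Theta T$. Then $r\sigma t^{2/3}=\frac32NT$. Put
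\[
z=\lfloor Vt+(\tfrac32T-2)N\rfloor,\quad z'=\lfloor Vt+N\log^2N\rfloor,\quad
S=\frac1{\sqrt{\chi N}}\sum_{z<x\le z'}\bar\om_x(t).
\]
The interpolating variable for $z'$ is $W_s-S$. Apply Proposition \ref{pr:comp} with $\psi(u)=u^2$ to both sites. For $z'$ the derivative is $\simeq0$. Indeed, by Theorem \ref{tm:tail}(a) we have $v_{Y_s}\ge\frac12\log^2N$ outside an event of probability $Ce^{-c(\log N)^{4/3}}$, and $\bar\pi_s(v)\le\ve^{-1}\int_{v-1}^\infty\pi_s$ is controlled by \eqref{eq:pi}. Subtracting the two results,
\begin{equation}\label{eq:cov}
\Ev[SW_0]\le\Ev[SW_T]+O(N^{-c}).
\end{equation}

We evaluate both sides by \eqref{eq:ibp} in the variables $\om_x(t)$, $z<x\le z'$, keeping $h_z(t)$ fixed. Construct the past from $\om(t)$ with the clocks of the reversed process. A particle added at $x$ becomes a second class particle of that process, with some position $Q_x^*$ at time $0$. It lowers $h_{x'}(0)$ by one for $x'\ge Q^*_x$. Thus $\sqrt{\chi N}D_xW_0\ge\ind\{Q_x^*\le-N\}$. The reversed process is a mirror image of the original one, so
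\[
N\,\Ev[SW_0]\ge\sum_{z<x\le z'}\Ph\{Q(t)\ge x+N\}\ge\Eh(Q(t)-z-N-1)_+-O(1).
\]
The last step uses Lemma \ref{lm:exp} for $x>z'$. On the other side, $\sqrt{\chi N}D_xW_T\le C\int_{v_x-1}^\infty\pi_T$. Consequently
\begin{equation}\label{eq:poly}
\Eh\bigl(Q(t)-Vt-\tfrac32NT\bigr)_+\le C\sum_{x>z}\int_{v_x-1}^\infty\Ev[w(\om_x(t))\pi_T(y)]\,dy+O(N^{1-c}).
\end{equation}

By Jensen's inequality, $\Lambda_T\ge\frac1T\int_0^T(\log Z_T-\hs_T)$. For $y\ge T$, the expectation on the right of \eqref{eq:poly} is therefore at most
\[
\Ev\Bigl[w(\om_x(t))\,e^{\frac1T\int_0^T\hs_T-\hs_T(y)}\Bigr]\cdot
\Ev\Bigl[Z_T(y)\,e^{-\frac1T\int_0^T\log Z_T}\Bigr].
\]
The exponent in the first factor is $\xi(a)$, with $0\le a\le1$ and $|a|^2=T/3+y-T+O(1)$. So this factor is at most $\exp\{T/6+(y-T)/2+o(y)\}$.

In the second factor the heat kernels contribute $\exp\{-y^2/2T+T/6+o(y)\}$. By \eqref{eq:she} and interpolation, $\|\tilde Z_T(y)\|_{m/(m-1)}\le Ce^{CT/m}$ with $C$ independent of $m\ge2$. H\"older's inequality with $m$ arbitrarily large shows that the terms $\tilde Z$ contribute at most $e^{T/24+o(T)}$.

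The product of the two factors is thus at most
\[
\exp\Bigl\{-\frac{(y-T/2)^2}{2T}+o(y)\Bigr\}.
\]
Since $v_x-1\ge\frac32T-3$, the right side of \eqref{eq:poly} is at most $Ne^{-T/2+o(T)}$. This is the first claim.

Now let $\vartheta=0$. Take $T=1$ and $z=\lfloor Vt+2N\rfloor$, and redefine $W_s=\tilde h_z(t)-\int\kappa\,\hs_s$. Step 1 of the previous proof and \eqref{eq:BG} give
\[
\frac d{ds}\Ev W_s^2\simeq\int\kappa(y)\,\Ev\,\partial_{a^y}W_s\,dy .
\]
Here $\partial_{a^y}W_s$ is a difference of two averages of $A^y_x$ over $x$, with weights independent of $y$. So the derivative is $\simeq0$, by \eqref{eq:small} with $\kappa$ in place of $\pi$. The same holds for $z'$, and \eqref{eq:cov} follows. Now $D_xW_T=0$ for $x>z$, while the lower bound on $\Ev[SW_0]$ is unchanged. Hence $\Eh(Q(t)-Vt-4N)_+=O(N^{1-c})$, which gives the second claim.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{tm:lil}]
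Fix $\alpha\in(0,1)$. Put $t_n=\exp(n^{1-\alpha})$ and $z_n=\lceil Vt_n+(\sigma+\alpha)t_n^{2/3}(\log n)^{1/3}\rceil$. By Lemma \ref{lm:up} and the Borel--Cantelli lemma, $Q(t_n)\le z_n$ for all large $n$. For such $n$, the second class particle started from $z_n$ at time $t_n$ bounds $Q$ from above at all later times.

We have $t_{n+1}-t_n\le Cn^{-\alpha}t_n$. By Theorem \ref{tm:tail}(a), the probability that this particle deviates from its characteristic by $t_n^{2/3}$ before time $t_{n+1}$ is at most $C\exp(-cn^{2\alpha/3})$, which is summable. So the limit superior is at most $(\sigma+\alpha)(1-\alpha)^{-1/3}$. Let $\alpha\to0$. Deviations to the left are treated in the same way.
\end{proof}

\section{Lower bound}\label{sc:lb}

Nothing remains to be proved if $\sigma=0$, so let $f''(\vr)>0$. We keep the parameters of Section \ref{sc:ub}, now with $T\to\infty$. The plan is to show that initial data at distance nearly $\frac32NT$ from the characteristic affect the final height with probability about $e^{-T/2}$.

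\head{Heights on a larger scale}
Define
\[
H(s,y)=T^{-1}\tilde h_{\lfloor Vts+NTy\rfloor}(ts),\qquad \Ec(F)=\frac12\int F'(y)^2\,dy .
\]
For fixed $s$, the process $H(s,\cdot)-H(s,0)$ is a rescaled random walk. By the moderate deviation principle \cite{Mog}, it satisfies a large deviation principle in the uniform norm on each compact interval, with speed $T$ and good rate function $\Ec$.

In particular, given $M,R,\eta>0$, outside probability $e^{-MT}$ it varies by less than $\eta$ on all sufficiently short subintervals of $[-R,R]$. By the Cauchy--Schwarz inequality this remains true for initial laws whose density with respect to $\mu$ has $L^2$ norm $e^{O(T)}$. It is therefore enough to prove the next three lemmas at fixed points, and shifts by a bounded number of sites do not matter. In these lemmas $\tau,R,\eta>0$ are fixed and $T$ is large.

\begin{lm}\label{lm:hl}
Let $\tau\le1$. For every $M$, with $\Pv$-probability at least $1-e^{-MT}$,
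\[
H(\tau,y)\ge H(0,v)-\frac{(y-v)^2}{2\tau}-\eta\qquad\text{for all }|y|,|v|\le R .
\]
\end{lm}

\begin{proof}
Take $v=0$ and fix $y$. Use Proposition \ref{pr:comp} with $\tau T$ in place of $T$ and with $z=\lfloor Vt\tau+NTy\rfloor$. Let $L=-T(y^2/2\tau+\eta/2)$. Choose a smooth convex $\psi$ with $(L-u)_+\le\psi(u)\le(L+1-u)_+$.

Restrict the integral in $\Lambda_{\tau T}$ to $[Ty,Ty+1]$. Jensen's inequality and \eqref{eq:she} give $\Ev e^{-mW_{\tau T}}\le\exp\{mTy^2/2\tau+o(T)\}$ for every $m\ge1$. Hence
\[
\Pv\{W_0\le L-1\}\le\Ev\psi(W_0)\le e^{-m\eta T/2+o(T)}+O(N^{-c}).
\]
Finally, $W_0\le T(H(\tau,y)-H(0,0))+\max_{|x|\le N}|\tilde h_x(0)-\tilde h_0(0)|$. Every fixed exponential moment of this maximum is bounded for large $N$.
\end{proof}

\begin{lm}\label{lm:loc}
Let $0<d\le1$ and $\tau\le d^{3/2}/40$. Let $H,H'$ be two processes with common clocks. Assume that their initial states are independent of the clocks, and that each has a density with respect to $\mu$ of $L^2$ norm at most $e^{9T}$. With probability at least $1-e^{-3T}$,
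\[
H(\tau,y)-H'(\tau,y)\le\sup_{|v-y|\le d}\bigl(H(0,v)-H'(0,v)\bigr)+\eta\qquad\text{for all }|y|\le R.
\]
\end{lm}

\begin{proof}
Fix $y$. Keep the clocks and the initial heights on $[y-d/2,y+d/2]$, and extend these heights by independent increments with law $\mu$. Let $\Pi$ be the average of the resulting value of $H(\tau,y)$ over the extension. By attractivity $\Pi$ is nondecreasing in the retained heights, and it commutes with the addition of constants. So $\Pi-\Pi'$ is at most the supremum of $H(0,\cdot)-H'(0,\cdot)$ over this interval.

For the stationary process, \eqref{eq:poinc}, \eqref{eq:Dh} and Lemma \ref{lm:up} give
\begin{align*}
\Ev(H(\tau,y)-\Pi)^2&\le\frac1{NT^2}\,\Eh\Bigl(|Q(t\tau)-Vt\tau|-\frac d2NT+C\Bigr)_+\\
&\le\exp\Bigl\{-\frac{d^3T}{54\tau^2}+o(T)\Bigr\}\le e^{-26T}.
\end{align*}
By the inequalities of Chebyshev and Cauchy--Schwarz, each of our two processes is within $\eta/4$ of its $\Pi$ outside probability $Ce^{-4T}$.
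\end{proof}

The forward and backward Hopf--Lax operators of $\partial_sF=\frac12(\partial_yF)^2$ are
\[
\Sc^+_\tau F(y)=\sup_v\Bigl\{F(v)-\frac{(y-v)^2}{2\tau}\Bigr\},\qquad
\Sc^-_\tau F(y)=\inf_v\Bigl\{F(v)+\frac{(y-v)^2}{2\tau}\Bigr\}.
\]

\begin{lm}\label{lm:hydro}
Let $\tau\le1/40$, and let $F$ be $2$-Lipschitz with $\Ec(F)\le1$. Normalize $H(0,0)=F(0)$, and condition the stationary process on $|H(0,\cdot)-F|\le\eta$ on $[-R-1,R+1]$. Then $|H(\tau,\cdot)-\Sc^+_\tau F|\le2\eta$ on $[-R,R]$ with probability tending to one. The same holds with the times $0$ and $\tau$ exchanged and $\Sc_\tau^-$ in place of $\Sc_\tau^+$.
\end{lm}

\begin{proof}
Reversing both time and space preserves the stationary process, and turns $H(s,y)$ into $-H(\tau-s,-y)$. So it suffices to prove the first statement. Its lower bound is Lemma \ref{lm:hl}. We prove the upper bound at a fixed point, which we take to be $0$.

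Let $\Upsilon_0(v)=v^2/2\tau$ for $|v|\le2\tau$, and $\Upsilon_0(v)=2|v|-2\tau$ otherwise. Then $F\le\Sc^+_\tau F(0)+\Upsilon_0$. Choose a smooth even $\Upsilon$ such that $\Upsilon'$ is supported in $[-2,2]$ and
\[
\Upsilon(0)=0,\quad|\Upsilon'|\le2,\quad\Upsilon''<1/\tau,\quad\Upsilon\ge\Upsilon_0-\eta/4\text{ on }[-1,1].
\]
Characteristics do not cross before time $\tau$. So $\Upsilon(s,\cdot)=\Sc^+_s\Upsilon$ is a smooth solution on $[0,\tau]$, with $\Upsilon(s,0)=0$. For $0\le u\le t\tau$ put
\[
m_x(u)=-\vr x+f(\vr)u+T\sqrt{\chi N}\,\Upsilon\Bigl(\frac ut,\frac{x-Vu}{NT}\Bigr),\qquad\vr_x=m_{x-1}-m_x .
\]
Let $\nu_u$ be the product measure whose marginals are the stationary ones with densities $\vr_x(u)$, and let $\phi_x$ be their parameters. Taylor expansion gives
\begin{equation}\label{eq:mf}
\dot m_x=p\phi_x-q\phi_{x+1}+O(N^{-3/2}),\qquad\sum_x\dot\vr_x^2=O(N^{-2}T^{-1}).
\end{equation}
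Take a site $x_0$ to the right of all sites where $\vr_x(u)\ne\vr$ for some $u$. With $z=\lfloor Vt\tau\rfloor$, define
\[
\Psi(u)=\Ev^{\nu_u}\bigl[h_z(t\tau-u)-h_{x_0}(0)\bigr]+m_{x_0}(u).
\]
Under $\nu_u$ we have $\Ev[g(\om_x)G(\om-\delta_x)]=\phi_x\Ev G$. By the backward equation and \eqref{eq:Dh}, the change of the running time therefore contributes $-\Ev^{\nu_u}[p\phi_Y-q\phi_{Y+1}]$ to $\Psi'(u)$.

By \eqref{eq:ibp}, the change of the measure contributes $\Ev^{\nu_u}\sum_{x>Y}\dot\vr_xw_x/\chi_x$, where $w_x$ and $\chi_x$ are now taken at density $\vr_x$. By Doob's inequality we may replace $w_x/\chi_x$ by $1$, at a cost $C(\sum\dot\vr_x^2)^{1/2}$. The sum then equals $\dot m_Y-\dot m_{x_0}$. So \eqref{eq:mf} gives $|\Psi(t\tau)-\Psi(0)|\le C(T+\sqrt{NT})=o(T\sqrt N)$.

For the process $H'$ started from $\nu_0$ with $H'(0,0)=0$, this says that the mean of $H'(\tau,0)$ tends to zero. The density of $\nu_0$ has $L^2(\mu)$ norm at most $e^{9T}$ and $L^4(\mu)$ norm at most $e^{CT}$. By Lemma \ref{lm:hl}, \eqref{eq:var} and H\"older's inequality, the mean of the negative part of $H'(\tau,0)$ also tends to zero. Thus $H'(\tau,0)\to0$ in probability. Moreover $H'(0,\cdot)\to\Upsilon$ uniformly on $[-1,1]$ in probability. Lemma \ref{lm:loc}, with $d=1$ and tolerance $\eta/4$, now gives $H(\tau,0)\le\Sc^+_\tau F(0)+7\eta/4$ with probability tending to one.
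\end{proof}

\head{A traveling wave}
Fix $a\in(0,1/10)$, $d=a/10$ and $\tau=1/n\le d^{3/2}/40$, with $n$ an integer. For $0\le s\le1$ let $B(s,\cdot)$ vanish on $(-\infty,-2a]$ and have a continuous piecewise linear derivative. This derivative takes the values $0,1,1,0$ at the nodes
\[
-2a,\qquad1-a-s,\qquad\tfrac32+a-s,\qquad\tfrac32+2a,
\]
and is zero beyond the outer two. Then $\partial_sB=\frac12(\partial_yB)^2$ and $\Ec(B(s,\cdot))=\frac5{12}+\frac{4a}3$. The slope of $B$ is one within distance $a$ of the path $\gamma(s)=\frac32(1-s)$. We let a small ramp travel along this path:
\[
U(s,y)=B(s,y)+\min\bigl\{(y-\gamma(s)+a/2)_+,\,a/2\bigr\}.
\]
Let $\underline U(s,\cdot)$ agree with $U(s,\cdot)$ on $[\gamma(s)-a/2,\infty)$, and continue it to the left with slope $2$. Then $\underline U\le U$, and $\underline U(s,y)=2y+2s+\text{const}$ for $y\le\gamma(s)$.

Write $U_j=U(j\tau,\cdot)$, $\underline U_j=\underline U(j\tau,\cdot)$ and $F_j=\Sc^-_\tau U_{j+1}$. Backwards in time, the concave corner of the ramp follows $\gamma$ and the convex corner opens into a fan. Thus $F_j=U_j$ except on the interval of length $\tau$ centered at $\gamma(j\tau)-a/2$. On that interval $F_j'$ rises linearly from $1$ to $2$. The energy $\Ec(U_j)$ is less than one and does not depend on $j$. Hence
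\begin{equation}\label{eq:jv}
F_j\ge U_j,\qquad\Ec(U_{j+1})-\Ec(F_j)=\frac\tau2\Bigl(\frac52-\frac73\Bigr)=\frac\tau{12}.
\end{equation}

Let $R=n+2$. Let $A_j$ be the event that $H(j\tau,\cdot)-F_j$ is within $\eta$ of some constant on $[-R,R]$. Let $E_j\subset A_j$ be the event that both $H(j\tau,\cdot)-F_j$ and $H((j+1)\tau,\cdot)-U_{j+1}$ are within $\eta$ of one common constant there.

The backward form of Lemma \ref{lm:hydro} gives $\Pv(E_j)\ge\exp\{-T\Ec(U_{j+1})-o(T)\}$. If $\eta$ is small, the moderate deviation principle gives $\Pv(A_j)\le\exp\{-T(\Ec(F_j)-a\tau)\}$. Fix such an $\eta$, with $(3n+1)\eta\le a/8$. By \eqref{eq:jv},
\begin{equation}\label{eq:step}
\Pv(E_j\mid A_j)\ge\exp\bigl\{-T\tau(\tfrac1{12}+2a)\bigr\},\qquad0\le j<n .
\end{equation}

\head{Proof of the lower bound}
We first prove the tail estimate, and then use it along a sparse sequence of times.

\begin{proof}[Proof of the lower bound in Theorem \ref{tm:tail}(b)]
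Let $H^-,H^+$ be stationary processes with common clocks. Their initial heights agree up to the site $x_*=\lfloor(\frac32-a)NT\rfloor$, and their initial increments beyond it are independent. Normalize $H^\pm(0,-1)=0$. Let $E_*$ be the event that, on $[-R,R]$, $H^-(0,\cdot)$ is within $\eta$ of $B(0,\cdot)$ and $H^+(0,\cdot)$ is within $\eta$ of
\[
B(0,y)+\min\{(y-\tfrac32+a)_+,\,a\}.
\]
The first of these profiles is at most $U_0$, and the second is at least $\underline U_0+a/2$. By the moderate deviation principle, $E_*$ has probability at least $\exp\{-T(\frac5{12}+Ca)\}$.

For each $j<n$, run a further process $H^j$ during $[j\tau,(j+1)\tau]$ with the same clocks. Start it from an independent configuration with law $\mu$ conditioned on $A_j$. From now on $E_j$ refers to $H^j$. The events $E_*,E_0,\dots,E_{n-1}$ are independent. By \eqref{eq:step}, they all occur with probability at least $\exp\{-T(\frac12+Ca)\}$.

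Take $a$ small. Then we lose at most half of this probability by requiring, in every step, the conclusion of Lemma \ref{lm:hl} for $H^+$ and that of Lemma \ref{lm:loc} for the pairs $(H^-,H^j)$ and $(H^j,H^+)$. We claim that on the resulting event, with $\eta_j=(3j+1)\eta$,
\begin{equation}\label{eq:ind}
H^-(j\tau,\cdot)\le U_j+\eta_j,\qquad H^+(j\tau,\cdot)\ge\underline U_j+\frac a2-\eta_j
\quad\text{on }[-R+j,R-j].
\end{equation}
This holds for $j=0$. Assume it for $j$, and let $|y|\le R-j-1$. Since $F_j\ge U_j$, the comparison of $H^-$ with $H^j$ gives the first inequality for $j+1$. For the second there are two cases.

{\sl Case 1:} $y\ge\gamma(j\tau)-a/4$. Then $F_j=\underline U_j$ on $[y-d,y+d]$. The comparison of $H^j$ with $H^+$ gives $H^+((j+1)\tau,y)\ge U_{j+1}(y)+a/2-\eta_{j+1}$.

{\sl Case 2:} $y<\gamma(j\tau)-a/4$. Lemma \ref{lm:hl} with $v=y+2\tau$ gives
\[
H^+((j+1)\tau,y)\ge\underline U_j(y+2\tau)-2\tau+\frac a2-\eta_j-\eta,
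\]
and here $\underline U_j(y+2\tau)-2\tau=\underline U_{j+1}(y)$.

This proves \eqref{eq:ind}. At $j=n$ and $y=0$ it yields $H^+(1,0)-H^-(1,0)\ge a/4$. On the other hand, by \eqref{eq:poinc} and \eqref{eq:Dh},
\[
NT^2\,\Ev\bigl(H^+(1,0)-H^-(1,0)\bigr)^2\le2\,\Eh\bigl(\lfloor Vt\rfloor-x_*-Q(t)\bigr)_+ .
\]
By Lemma \ref{lm:exp}, the $L^m$ norm of $Q(t)-Vt$ is at most $C_mNT^{2/3}$. H\"older's inequality with large $m$ therefore gives
\[
\Ph\bigl\{Q(t)-Vt<-(\tfrac32-2a)NT\bigr\}\ge\exp\{-T(\tfrac12+Ca)\},
\]
where $C$ does not depend on $a$. Given $t$ and $r$, choose $T=2r^3(1-4a/3)^{-3}$, so that $(\frac32-2a)NT=r\sigma t^{2/3}$. Letting $a\to0$ proves the bound for the left tail. Lemmas \ref{lm:hl}--\ref{lm:hydro} are invariant under $y\mapsto-y$, so the mirror image of the wave gives the right tail.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{tm:lil}]
We treat the limit superior under $\Pv$; the limit inferior is symmetric. Let $\mathcal G_s$ be generated by $\om(0)$ and the clocks up to time $s$. The quantity $\mathcal V(t)=\Ev\,\Vv(h_z(t)-h_0(0)\mid\mathcal G_0)$ does not depend on $z$. By \eqref{eq:var} and Lemma \ref{lm:exp} it is at most $Ct^{2/3}$ for $t\ge1$. For $X=h_z(t)-h_0(0)$ and $s\le t$, the Markov property and stationarity give
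\begin{equation}\label{eq:noise}
\Ev\bigl(\Ev[X\mid\mathcal G_s]-\Ev[X\mid\mathcal G_0]\bigr)^2=\mathcal V(t)-\mathcal V(t-s).
\end{equation}
Fix $\alpha\in(0,1)$ and let $\theta_n=\exp(n^{1+\alpha})$. Note that $\theta_n/\theta_{n-1}\ge\exp(n^\alpha)$. By the pigeonhole principle, for large $n$ there is $t_n\in[\theta_n,2\theta_n]$ with
\begin{equation}\label{eq:pig}
\mathcal V(t_n)-\mathcal V(t_n-2\theta_{n-1})\le Ct_n^{2/3}\,\theta_{n-1}/\theta_n .
\end{equation}
Put
\[
z_n=\bigl\lfloor Vt_n+\sigma t_n^{2/3}((1-\alpha)\log n)^{1/3}\bigr\rfloor,\quad
O_n=\{Q(t_n)>z_n\},\quad \ell_n=\theta_n^{2/3}\log^2\theta_n .
\]
Let $\Fc_n$ be generated by the clocks up to time $2\theta_n$ and by $\om_x(0)$ for $|x|\le\ell_n$.

We first show that $O_n$ is nearly $\Fc_n$-measurable. A particle added at $x$ cannot change the path of $Q$ before $Q_x$ meets it. So $|D_x\ind_{O_n}|\le\ind\{Q_x(t_n)=Q(t_n)\}$. By \eqref{eq:poinc} and Lemma \ref{lm:exp},
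\[
\Ev\,\Vv(\ind_{O_n}\mid\Fc_n)\le C\sum_{|x|>\ell_n}\exp\{-c|x|t_n^{-2/3}\},
\]
which is summable in $n$. Hence there are $O_n'\in\Fc_n$ with $\sum\Pv(O_n\triangle O_n')<\infty$.

Next we bound $\Pv(O_n\mid\Fc_{n-1})$ from below. Let $\ell=\lceil t_n^{2/3}\rceil$, which exceeds $\ell_{n-1}$ for large $n$. Put $I=(-2\ell,-\ell]\cap\Zb$, $S=\sum_{x\in I}\bar\om_x(0)$ and $X=h_{z_n}(t_n)-h_0(0)$. We have $Q_x\le Q$ for $x\in I$. So \eqref{eq:ibp} and \eqref{eq:Dh} give
\[
\Ev[SX\mid\Fc_{n-1}]=\sum_{x\in I}\Ev\bigl[w_x\ind\{Q_x(t_n)>z_n\}\mid\Fc_{n-1}\bigr]
\le\chi\ell\,\Pv(O_n\mid\Fc_{n-1})+C\sqrt\ell .
\]
By Theorem \ref{tm:tail}(b), $\Ev[SX]\ge\chi\ell\,\Ph\{Q(t_n)>z_n+2\ell\}\ge\chi\ell/n$ for large $n$.

To compare the conditional and unconditional means, let $X_1=\Ev[X\mid\mathcal G_{2\theta_{n-1}}]$ and $X_0=\Ev[X\mid\om_x(0),\,|x|>\ell_{n-1}]$. Then
\[
\Ev[SX\mid\Fc_{n-1}]-\Ev[SX]=\Ev[S(X_1-X_0)\mid\Fc_{n-1}].
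\]
By \eqref{eq:noise}, \eqref{eq:pig} and \eqref{eq:poinc}, $\Ev(X_1-X_0)^2\le C(\ell\,\theta_{n-1}/\theta_n+\ell_{n-1})$. Since $\Ev S^2=\chi\ell$, we conclude that $\Pv(O_n\mid\Fc_{n-1})\ge1/n-e_n$, where $e_n\ge0$ and
\[
\Ev e_n\le C\bigl(\theta_{n-1}/\theta_n+\ell_{n-1}/\ell\bigr)^{1/2}.
\]
These bounds are summable. Thus $\sum\Pv(O_n'\mid\Fc_{n-1})=\infty$ almost surely. By L\'evy's conditional Borel--Cantelli lemma infinitely many $O_n'$ occur, and so do infinitely many $O_n$. The limit superior is therefore at least $\sigma((1-\alpha)/(1+\alpha))^{1/3}$. Let $\alpha\to0$.
\end{proof}

\end{document}
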